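\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,graphicx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ls}{\mathsf{L}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\sg}{\mathsf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Store or Sample: A Sharp Memory Threshold for\\ Stochastic Composite Nonconvex Optimization}
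\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much memory is needed to beat stochastic gradient methods on smooth nonconvex expectation problems. The algorithm knows the loss, sees every data point in full, and may compute anything. It reads the data once and keeps $S$ bits between samples. We construct a loss in polylogarithmic dimension, with data points of $O(\log(1/\eps))$ bits, on which every algorithm with $S\le\eps^{-2}/\polylog(1/\eps)$ needs $\widetilde\Omega(\eps^{-3})$ samples to find an $\eps$-stationary point. If only the expected loss has to be smooth, the bound becomes $\widetilde\Omega(\eps^{-4})$. ProxSARAH and SGD attain these rates with polylogarithmic memory, whereas $\widetilde O(\eps^{-2})$ samples suffice once $\widetilde O(\eps^{-2})$ bits are available. Up to logarithmic factors, extra memory therefore brings no worst-case gain until it can hold a statistically sufficient data set. The lower bounds are unconditional and do not use an oracle model.

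\medskip
\noindent\textbf{Keywords:} Stochastic nonconvex optimization; variance reduction; memory--sample trade-off; lower-bound complexity; expectation minimization.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the composite expectation problem
\begin{equation}\label{eq:prob}
\min_{w\in\R^d}\Big\{F(w):=f(w)+\psi(w)\Big\},\qquad f(w):=\E_{\xi\sim\mathbb P}\,f(w;\xi).
\end{equation}
The data point $\xi$ follows an unknown distribution $\mathbb P$ on a finite set $\Xi$. The loss $f(\cdot\,;\cdot)$ is known, and it is differentiable but possibly nonconvex in $w$. The regularizer $\psi$ is a known proper, closed and convex function. One can process the data points as they arrive, or store them and solve the resulting finite-sum problem. This paper is about the gap between these two approaches.

\paragraph{Motivation:}
Pham, Nguyen, Phan and Tran-Dinh \cite{pham} showed that ProxSARAH finds an $\eps$-stationary point of \eqref{eq:prob} from $O(\eps^{-3})$ samples, and pointed out that no lower bound was available. Arjevani et al.\ \cite{arjevani} then proved that this rate is optimal when a high-dimensional loss is hidden behind a gradient oracle.

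In a learning problem the loss is not hidden, and $\xi$ is a record that the algorithm can read. With this access the $\eps^{-3}$ bound fails in moderate dimension, because $\widetilde O(d\eps^{-2})$ stored records determine the gradient throughout the relevant region. The advantage of a recursive gradient estimator is that it stores only a few vectors. It is natural to expect that a replay buffer, a sketch of the data or a local model of $f$ would give part of the statistical gain for part of the memory. We show that in the worst case they do not.

\paragraph{Related work:}
The $O(\eps^{-4})$ rate of SGD is due to \cite{ghadimi}. The SARAH estimator \cite{sarah} gives $O(\eps^{-3})$ under average smoothness \cite{spider,spiderboost,pham}. Matching oracle lower bounds were proved in \cite{arjevani}, building on \cite{carmon}. They were recently extended to bounded noise \cite{jin} and to individually smooth finite sums \cite{peng}. Uniform convergence of nonconvex gradients is studied in \cite{mei}, and \cite{foster} separates sample complexity from oracle complexity for convex problems.

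Memory--sample lower bounds for learning were conjectured in \cite{svw} and established for parities in \cite{raz}; see also \cite{grt}. For parities with small bias, the memory bound of \cite{gklr} grows like the reciprocal of the bias, whereas our application needs its square. For continuous problems, such trade-offs are known for linear regression \cite{ssv,openai}, and memory--query trade-offs are known for convex optimization \cite{marsden,menart}. We know of no earlier memory--sample lower bound for finding stationary points of smooth nonconvex problems.

\paragraph{Our approach and contribution:}
Let $\sigma^2$ bound the variance of the stochastic gradients, let $L$ be the smoothness constant, and let $\Delta$ bound the initial gap.
\begin{itemize}
\item[(a)] \textbf{Optimality among all small-memory algorithms:}
With fewer than about $\sigma^2\eps^{-2}$ bits, every one-pass algorithm needs $\widetilde\Omega(\sigma L\Delta\eps^{-3})$ samples when $\eps$ is small (Theorem~\ref{th:lower}). This holds even if every sample loss is $L$-smooth and the gradient noise is surely bounded.
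\item[(b)] \textbf{The bounded-variance setting:}
If only $f$ has to be $L$-smooth, then the same memory forces $\widetilde\Omega(\sigma^2L\Delta\eps^{-4})$ samples for $L\Delta\le\sigma^2$. This is the rate of SGD.
\item[(c)] \textbf{A sharp threshold:}
In polylogarithmic dimension, both bounds are tight in memory and in samples. The sample complexity drops to $\widetilde\Theta(\eps^{-2})$ when the memory passes $\widetilde\Theta(\eps^{-2})$ bits (Corollary~\ref{co:threshold}).
\end{itemize}

Our objective contains a hidden path of about $T$ \emph{links}. The content of each link gives the address of the next, and every stationary point reveals the last address. A sample carries one noisy label in which all links are superposed. Reading a link at a known address takes about $M\approx\sigma^2\eps^{-2}$ samples. Reading it without its address should require storing about $M$ labels.

The difficulty is that a stored label is informative about all links at once. With $S$ stored labels the total information is of order $TS/M$. Removing the future links one by one in total variation therefore works only for $S\ll M/T$. To reach $S\approx M$, we keep the future links and show that the law of the memory state is close to a low-degree polynomial in each of them. The proof is a recursion on the two halves of the path, so the approximation error is amplified only $\log T$ times.

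Several ingredients come from earlier work. Hidden paths are standard in lower bounds for local search \cite{vavasis,hubacek,bubeck}. Smooth gates come from \cite{carmon}, and a two-level nested chain appears in \cite{kornowski}. Weak signals spread over many samples are used in \cite{peng,jin}. Truncating a branching program at the first step where its degree becomes large is the method of Forbes and Kelley \cite{forbes}; see also \cite{hlv}. Preserving the $L_1$ norm on a subspace by random sampling goes back to Schechtman \cite{schechtman}.

\paragraph{Comparison:}
Table~\ref{tbl:compare} lists the relevant bounds. Oracle lower bounds restrict the access to a sample and allow any memory. Ours allows any access and restricts the memory. The third row shows that some restriction is necessary.

\begin{table}[ht]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{lccccc}\toprule
\textbf{Result} & \textbf{Access} & \textbf{Dimension} & \textbf{Memory} & \textbf{Smooth samples} & \textbf{Bounded variance}\\ \midrule
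Lower bound \cite{arjevani} & gradients & $\mathrm{poly}(1/\eps)$ & any & $\Omega(\eps^{-3})$ & $\Omega(\eps^{-4})$\\
ProxSARAH, SGD \cite{pham,ghadimi} & gradients & any & $\widetilde O(d)$ & $O(\eps^{-3})$ & $O(\eps^{-4})$\\
Storing the data & unrestricted & any & $\widetilde O(d\eps^{-2})$ & $\widetilde O(d\eps^{-2})$ & $\widetilde O(d\eps^{-2})$\\
\textbf{Lower bound (this work)} & unrestricted & $\polylog(1/\eps)$ & $\eps^{-2}/\polylog(1/\eps)$ & $\widetilde\Omega(\eps^{-3})$ & $\widetilde\Omega(\eps^{-4})$\\ \bottomrule
\end{tabular}}
\caption{Samples needed to find an $\eps$-stationary point, for fixed $L$, $\Delta$ and $\sigma$. Memory is in bits. In the last two rows a data point has $O(\log(1/\eps))$ bits.}\label{tbl:compare}
\end{table}

\paragraph{Paper organization:}
Section~\ref{sec:tools} gives the assumptions, the computational model and one analytic tool. Section~\ref{sec:lower} constructs the hard instance and states the lower bound. Section~\ref{sec:upper} gives the matching upper bounds. The proofs are in the appendices.

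\section{Mathematical tools and preliminary results}\label{sec:tools}

\subsection{Basic notation and concepts}
We write $\norm{\cdot}$ for the Euclidean norm and $\norm{\cdot}_1$ for the $\ell_1$ norm. The logarithm $\log$ has base two, and $\widetilde O,\widetilde\Omega,\widetilde\Theta$ hide powers of logarithms. The letter $C$ denotes absolute constants. \emph{Fresh signs} are uniform $\pm1$ variables, independent of each other and of everything else. Distributions on finite sets are row vectors.

\subsection{Fundamental assumptions}
\begin{assumption}[Bounded gap and smooth objective]\label{as:gap}
We have $F(0)-\inf F\le\Delta$, and $\nabla f$ is $L$-Lipschitz.
\end{assumption}
\begin{assumption}[Bounded variance]\label{as:var}
For all $w$, $\E\norm{\nabla f(w;\xi)-\nabla f(w)}^2\le\sigma^2$.
\end{assumption}
\begin{assumption}[Average smoothness]\label{as:avg}
For all $w,w'$, $\E\norm{\nabla f(w;\xi)-\nabla f(w';\xi)}^2\le L^2\norm{w-w'}^2$.
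\end{assumption}
The \emph{smooth-sample setting} imposes all three assumptions, as in \cite{pham}. The \emph{bounded-variance setting} imposes the first two. We put
\[
T_\star:=\frac{L\Delta}{\sigma\eps}\ \text{ in the smooth-sample setting},\qquad
T_\star:=\frac{L\Delta}{\eps^2}\ \text{ in the bounded-variance setting}.
\]
For $T_\star\ge1$ and $\eps\le\sigma$, the rates of ProxSARAH and SGD then both read $O(T_\star\sigma^2\eps^{-2})$.

\subsection{Optimality conditions}
Let $\eta:=1/(2L)$ and $G_\eta(w):=\eta^{-1}\big(w-\prox_{\eta\psi}(w-\eta\nabla f(w))\big)$. A point $w$ is \emph{$\eps$-stationary} if $\norm{G_\eta(w)}\le\eps$. For $\psi=0$ this means $\norm{\nabla f(w)}\le\eps$.

\subsection{Streaming algorithms}
An \emph{algorithm with $S$ bits and $m$ samples} has a random seed and a state in $\{0,1\}^S$, initially zero. It receives independent samples $\xi_1,\dots,\xi_m$ from $\mathbb P$. The $j$th state is an arbitrary function of the seed, of $j$, of the previous state and of $\xi_j$. The output is an arbitrary function of the seed and the last state. These functions may depend on the loss, on $\psi$ and on all parameters, but not on $\mathbb P$. Thus computation, working space within a step, randomness and the description of the loss are all free.

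\subsection{Basic properties of polynomials on the cube}
Every $p:\{\pm1\}^n\to\R$ has a multilinear expansion $p(x)=\sum_A\widehat p(A)\prod_{i\in A}x_i$. For uniform $x$, each coefficient is at most $\E|p|$ in absolute value. Hence
\begin{equation}\label{eq:sup}
\max|p|\le\Gamma\,\E|p|\quad\text{if $p$ has at most $\Gamma$ monomials.}
\end{equation}
We also use Bonami's inequality \cite[Chapter 9]{odonnell}: for $0\le\varrho\le1$,
\begin{equation}\label{eq:bonami}
\Big(\sum_A\varrho^{2|A|}\widehat p(A)^2\Big)^{1/2}\le\big(\E|p|^{1+\varrho^2}\big)^{1/(1+\varrho^2)}.
\end{equation}
The next lemma is the only place where the memory bound enters. Its proof is in Appendix~\ref{ap:tech}.

\begin{lemma}\label{le:trunc}
Let $M,q$ be positive integers, and let $V,\Rs,I$ be finite sets with $|V|\le2^M$ and $|\Rs|\le\min\{M/4,2^{q-8}\}$. Let $\Psi:\Z^I\to\R^V$ satisfy $\norm{\Psi}_1\le2^M$ everywhere. For $x=(x^t_j)\in\{\pm1\}^{\Rs\times I}$, let $\beta_j$ be $\sum_{t\in\Rs}x^t_j$ plus $M$ fresh signs, and put $\bar\Psi(x):=\E[\Psi(\beta)\mid x]$. Let $\Pi$ delete every monomial that contains at least $q$ variables with the same upper index $t$. Then, for uniform $x$,
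\[
\E\norm{\bar\Psi-\Pi\bar\Psi}_1\le|\Rs|\,2^{9-q}\big(1+\E\norm{\Psi(\beta)}_1\big).
\]
\end{lemma}

\section{The hard instance and lower-bound analysis}\label{sec:lower}

\subsection{An objective with a hidden path}\label{subsec:land}
Fix $K\ge2$ and put $T:=2^K-1$. Let $\Cc\subset\{\pm1\}^b$ be a code with $\ip{c,c'}\le b/8$ for distinct $c,c'\in\Cc$, and write $\hat c:=c/\sqrt b$. The variable $w=(w_1,\dots,w_K)$ consists of $K$ \emph{registers} $w_k\in\R^b$.

\paragraph{Addresses:}
An \emph{address} is a word $a\in(\Cc\cup\{0\})^K$. Position $k$ is \emph{empty} if $a_k=0$ and \emph{occupied} otherwise. A sequence of \emph{secrets} $\bc=(c_1,\dots,c_{T+1})\in\Cc^{T+1}$ defines a path $a^0,\dots,a^T$. We start at $a^0=0$. To obtain $a^{t+1}$ from $a^t$, we write $c_{t+1}$ in the lowest empty position and empty all positions below it. The occupied positions of $a^t$ are then the ones in the binary expansion of $t$. The address $a^t$ depends only on $c_1,\dots,c_t$, and for $t\ge1$ its lowest occupied position holds $c_t$. \emph{Link $t$} has address $a^t$ and \emph{content} $c_{t+1}$.

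\paragraph{Building blocks:}
Let $\chi(s):=3s^2-2s^3$ on $[0,1]$, extended by $0$ to the left and $1$ to the right. Put
\[
\kappa:=16K,\qquad\ell_k:=600K(2+6/\kappa)^{k-1},\qquad E_k:=\kappa^2\ell_k/2 .
\]
For $u\in\R^b$ and $c\in\Cc$, write $\rho:=\norm{u}$, $z_c:=\ip{\hat c,u}/\rho$ and $\zeta_c:=\max\{4z_c-3,0\}$. We define gates $g$, ramps $\gamma$, a pointer $\pi$ and a wall $\omega$, extended to $u=0$ by continuity:
\begin{align*}
g_k^0(u)&:=1-\chi(\rho/\ell_k-1), & g_k^c(u)&:=\chi(\rho/\ell_k-2)\,\chi(16z_c-14),\\
\gamma_k^c(u)&:=\alpha_k(\rho)\,\zeta_c^2, & \alpha_k(\rho)&:=E_k\,\chi(\rho/\ell_k-1)+\kappa\!\int_0^\rho\![\chi(s-1)-\chi(s-3\ell_k)]\,ds,\\
\pi(u)&:=\varpi(\rho)\,u/\rho, & \varpi(\rho)&:=6\!\int_0^\rho\![1-\chi(s-3)]\,ds,\qquad \omega(\rho):=4\!\int_0^\rho\!\min\{s,1\}\,ds .
\end{align*}
Each address $a$ carries $b+1$ \emph{features}:
\begin{align*}
\phi_{a,0}(w)&:=\gamma_k^{a_k}(w_k)\prod_{j>k}g_j^{a_j}(w_j), &&k\text{ the lowest occupied position of }a,\\
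(\phi_{a,1},\dots,\phi_{a,b})(w)&:=\frac{\pi(w_k)}{\sqrt b}\prod_{j\ne k}g_j^{a_j}(w_j), &&k\text{ the lowest empty position of }a.
\end{align*}
If there is no such position, the corresponding features are zero. For an array $\vartheta=(\vartheta_{a,i})$, let
\[
\Phi_\vartheta:=\sum_a\sum_{i=0}^b\vartheta_{a,i}\,\phi_{a,i},\qquad W(w):=\sum_{k=1}^K\omega(\norm{w_k}).
\]
The \emph{planted array} $\theta$ has the row $\theta^t:=(1,c_{t+1})\in\{\pm1\}^{b+1}$ at address $a^t$, for $0\le t\le T$, and is zero elsewhere.

The function $W-\Phi_\theta$ runs a binary counter. When the registers spell $a^t$, the pointer pushes the lowest empty register towards $c_{t+1}$, and a ramp carries it outwards. The gates then switch off the lower ramps, so the lower registers can be reused. Appendix~\ref{ap:land} proves the following lemma.

\begin{lemma}\label{le:land}
There is an absolute constant $C\ge1$ such that the following holds with $\Lambda:=CK^3$.
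\begin{itemize}
\item[$\mathrm{(a)}$] If $\norm{\vartheta}_\infty\le1$, then $|\Phi_\vartheta|\le2^K\Lambda$, $\norm{\nabla\Phi_\vartheta}\le\Lambda$, and $\nabla\Phi_\vartheta$ is $\Lambda$-Lipschitz.
\item[$\mathrm{(b)}$] If $\norm{\nabla(W-\Phi_\theta)(w)}\le1/2$, then $c_T$ is the unique $c\in\Cc$ with $g_1^c(w_1)>0$.
\end{itemize}
\end{lemma}

\subsection{The loss and the data distribution}\label{subsec:data}
Let $M$ be an integer larger than a suitable absolute constant, and put $\lambda:=\log M$. Assume that
\begin{equation}\label{eq:K}
4\le2^K\le M/\lambda^5 .
\end{equation}
The remaining parameters are
\begin{gather*}
q:=\lceil5\lambda^2\rceil,\qquad D:=3q\lceil\lambda\rceil,\qquad R:=M^5,\qquad\Gamma:=(2R)^D,\qquad N:=\Gamma^5,\\
b:=\lceil300\ln N\rceil=O(\lambda^4),\qquad Y:=\lceil4\lambda\sqrt M\rceil,\qquad m:=2^{K-1}M .
\end{gather*}
A polynomial of degree at most $D$ in $b+R$ signs has at most $\Gamma$ monomials. The code $\Cc$ will have $N$ elements. We also fix a table of signs $\sg(a,r)$, indexed by the addresses $a$ and by $r\in\{1,\dots,R\}$.

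Given the secrets $\bc$, a sample is generated as follows. Draw $i\in\{0,\dots,b\}$ and $r\in\{1,\dots,R\}$ uniformly and independently. Form the label
\begin{equation}\label{eq:label}
y:=\sum_{t=0}^T\sg(a^t,r)\,\theta^t_i+\big(\text{a sum of $(K+1)M$ fresh signs}\big),
\end{equation}
and let $\bar y$ be its projection onto $[-Y,Y]$. The sample is $\xi:=(i,r,\bar y)$, and its law is $\mathbb P_{\bc}$. The sample space has at most $M^6$ elements. The loss is
\begin{equation}\label{eq:loss}
\bar f(w;\xi):=W(w)-(b+1)\,\bar y\sum_a\sg(a,r)\,\phi_{a,i}(w).
\end{equation}
It does not depend on $\bc$. Its expectation is $W-\Phi_{\widehat\theta}$, where $\widehat\theta_{a,i}:=\E[\bar y\,\sg(a,r)\mid i]$. A random code and table have the properties we need; see Appendix~\ref{ap:table}.

\begin{lemma}\label{le:table}
The code and the table can be chosen so that the following statements hold.
\begin{itemize}
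\item[$\mathrm{(a)}$] Distinct codewords satisfy $\ip{c,c'}\le b/8$.
\item[$\mathrm{(b)}$] All but a $2/M$ fraction of the sequences $\bc$ satisfy $\norm{\widehat\theta-\theta}_\infty\le2/M$. We call them good.
\item[$\mathrm{(c)}$] For $a\ne0$, let $a[c]$ be $a$ with $c$ written in its lowest occupied position. Every polynomial $p$ of degree at most $D$ on $\{\pm1\}^b\times\{\pm1\}^R$ satisfies
\[
\Big|\frac1N\sum_{c\in\Cc}\big|p\big(c,\sg(a[c],\cdot)\big)\big|-\E|p|\Big|\le\frac{\E|p|}{10M},
\]
where $\E|p|$ is the average over the whole cube.
\end{itemize}
\end{lemma}

\subsection{Analysis of the stream: Key estimates}\label{subsec:key}
From now on the secrets are independent and uniform in $\Cc$. We fix pairs $(i_j,r_j)$ for $1\le j\le m$, with distinct $r_j$. Link $t$ contributes the sign
\[
x^t_j:=\sg(a^t,r_j)\,\theta^t_{i_j}
\]
to the $j$th label. We call these signs the \emph{variables of link $t$}. They depend only on $c_1,\dots,c_{t+1}$, and each has degree at most one in the coordinates of $c_{t+1}$. We need three definitions.
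\begin{itemize}
\item A \emph{program} on a time interval $I=(\tau_0,\tau_1]\subset(0,m]$ consists of a start state in $V:=\{0,1\}^M$ and stochastic matrices $A_j(y)$ on $V$, for $j\in I$ and $y\in\Z$.
\item A \emph{segment of height $h$} is a set $\Ss=\{t_0,\dots,t_0+2^h-1\}$ of links, together with fixed values of $c_1,\dots,c_{t_0}$. Its secrets are $c_\Ss:=(c_{t_0+1},\dots,c_{t_0+2^h})$. We write $P(c_\Ss)\in\R^V$ for the law of the final state of a program when its $j$th label is $\sum_{t\in\Ss}x^t_j$ plus $(h+1)M$ fresh signs.
\item A \emph{weight of order $o$} is the absolute value $Z$ of a polynomial in the earlier variables $x^t_j$, $t\in\Ss$, $j\le\tau_0$, whose degree in the variables of each link is at most $o$. Weights represent what the state has learned before time $\tau_0$.
\end{itemize}
Put $\delta_h:=M^{3h}2^{K+9-q}$ and $B_h:=2^{2^h(1+hq\lambda)}$. By \eqref{eq:K}, we have $\delta_h\le1/M$ and $B_h\le2^M$ for $h\le K$. The following property says that $2^hM$ samples are too few to read the end of a segment of height $h$.

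\medskip\noindent\textbf{Property $\mathsf A_h$.}
\emph{For every segment of height $h$ and every program on an interval of length at most $2^hM$, there is $Q(c_\Ss)\in\R^V$ such that:}
\begin{itemize}
\item[(i)] \emph{when the other secrets are fixed, $Q$ is a polynomial of degree at most $(h+1)q$ in the last secret $c_{t_0+2^h}$;}
\item[(ii)] \emph{$\norm{Q}_1\le B_h$ for all $c_\Ss$;}
\item[(iii)] \emph{$\E\big[Z\norm{P-Q}_1\big]\le\delta_h\,\E Z$ for every weight $Z$ of order $(K-1-h)q$.}
\end{itemize}

The first estimate shows that an unfinished left half hides every link of the right half. The second closes the induction. They are proved in Appendices~\ref{ap:hide} and~\ref{ap:rec}.

\begin{lemma}\label{le:hide}
Let $1\le h\le K$ and assume $\mathsf A_{h-1}$. Consider a segment of height $h$ with left half $\Ls$ and right half $\Rs$, and a program on an interval $I$ of length at most $2^{h-1}M$. Then there is an $\R^V$-valued polynomial $\nu$ in the variables $x^t_j$, $t\in\Rs$, $j\in I$, with the following properties. Its degree in each link is less than $q$, its coefficients depend only on $c_\Ls$, and $\norm{\nu}_1\le2^{2^hq\lambda}B_{h-1}$. Moreover,
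\[
\E\big[Z\norm{P-\nu}_1\big]\le\tfrac12\delta_h\,\E Z\quad\text{for every weight $Z$ of order $(K-h)q$.}
\]
\end{lemma}

\begin{lemma}\label{le:rec}
Property $\mathsf A_h$ holds for $0\le h\le K-1$.
\end{lemma}

Applying Lemma~\ref{le:hide} to the whole path gives the next statement; see Appendix~\ref{ap:guess}.

\begin{lemma}\label{le:guess}
Let $\bc$ be uniform. An algorithm with $M$ bits and $m=2^{K-1}M$ samples from $\mathbb P_{\bc}$ outputs $c_T$ with probability at most $3/M$.
\end{lemma}

\subsection{Lower-bound complexity for the expectation problem \eqref{eq:prob}}
Our main result follows by rescaling the loss \eqref{eq:loss}. The details are in Appendix~\ref{ap:lower}.

\begin{theorem}\label{th:lower}
Consider either setting of Section~\ref{sec:tools}, with $\psi=0$. Let $\sigma/\eps$ exceed a suitable absolute constant, and put $\Theta:=\log(\sigma/\eps)$. Assume that $T_\star\ge\Theta^8$ and $d\ge\Theta^6$. Then there are a set $\Xi$ with $|\Xi|\le(\sigma/\eps)^{12}$, a loss on $\R^d\times\Xi$, and a finite family of distributions on $\Xi$ that satisfy the assumptions of the setting, with the following property. For every algorithm with
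\[
\text{at most }\ \frac{\sigma^2}{\eps^2\,\Theta^{17}}\ \text{ bits}\qquad\text{and at most}\quad\frac{\sigma^2}{\eps^2\,\Theta^{40}}\min\Big\{T_\star,\frac{\sigma^2}{\eps^2}\Big\}\ \text{ samples},
\]
there is a distribution in the family under which the output is $\eps$-stationary with probability at most $1/10$.

These distributions satisfy $\norm{\nabla f(w;\xi)-\nabla f(w)}\le\sigma$ for all $w$ and $\xi$. In the smooth-sample setting, every $f(\cdot\,;\xi)$ has an $L$-Lipschitz gradient.
\end{theorem}

The minimum equals $T_\star$ when $\eps\le\sigma^3/(L\Delta)$ in the smooth-sample setting, and when $L\Delta\le\sigma^2$ in the bounded-variance setting. In these regimes the bound matches ProxSARAH and SGD in all four parameters, up to the power of $\Theta$.

\begin{remark}
The loss is fixed in advance and is known to the algorithm. We obtain it by the probabilistic method, so we do not claim that it can be evaluated in polynomial time. We made no effort to reduce the powers of $\Theta$.
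\end{remark}

\section{Matching upper bounds and the memory threshold}\label{sec:upper}
Both upper bounds below use known methods. Part (a) is ProxSARAH \cite{pham} with averaging step-size one, as in \cite{spiderboost}, or mini-batch SGD. Part (b) is a covering argument. Appendix~\ref{ap:upper} gives proofs that account for the number of bits.

\begin{theorem}\label{th:upper}
Let $\eps\le\sigma$ and $T_\star\ge1$. In either setting and for any $\psi$, each of the following budgets suffices to find an $\eps$-stationary point of \eqref{eq:prob} with probability at least $2/3$.
\begin{itemize}
\item[$\mathrm{(a)}$] $O(T_\star\sigma^2\eps^{-2})$ samples and $O(d\log\Upsilon)$ bits. Here $\Upsilon:=2+d+(\sigma+G_0)/\eps+L\Delta/\eps^2$, and $G_0$ is a known bound on $\norm{\nabla f(0)}$. For $\psi=0$ one can take $G_0=\sqrt{2L\Delta}$.
\item[$\mathrm{(b)}$] $n=O\big(d\sigma^2\eps^{-2}\log(2+L\Delta/\eps^2)\big)$ samples and $n\lceil\log|\Xi|\rceil$ bits.
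\end{itemize}
\end{theorem}

To combine the bounds, fix $L,\Delta,\sigma$ and $\psi=0$, and let $d:=\lceil\Theta^6\rceil$. Let $\mathfrak m(S)$ be the least number of samples with the following property. For every loss with $|\Xi|\le(\sigma/\eps)^{12}$, some algorithm with $S$ bits succeeds with probability at least $2/3$ under every distribution that satisfies the assumptions.

\begin{corollary}\label{co:threshold}
As $\eps\to0$, the quantity $\mathfrak m(S)$ behaves as follows, where $C$ is an absolute constant:
\begin{center}
\begin{tabular}{lcc}\toprule
Memory & Smooth samples & Bounded variance\\ \midrule
$\Theta^C\le S\le\eps^{-2}\Theta^{-C}$ & $\widetilde\Theta(\eps^{-3})$ & $\widetilde\Theta(\eps^{-4})$\\
$S\ge\eps^{-2}\Theta^{C}$ & $\widetilde\Theta(\eps^{-2})$ & $\widetilde\Theta(\eps^{-2})$\\ \bottomrule
\end{tabular}
\end{center}
\end{corollary}

\section{Conclusions}
ProxSARAH and SGD are sample-optimal, up to logarithmic factors, among all one-pass algorithms with fewer than about $\sigma^2\eps^{-2}$ bits of memory. This holds in the parameter ranges given after Theorem~\ref{th:lower}, with a known loss and with data points of logarithmic length. In polylogarithmic dimension the memory bound is also tight, so any polynomial saving in samples costs essentially as much memory as storing a sufficient data set.

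Three questions remain open. In larger dimension, our upper and lower bounds on the memory threshold differ by a factor $d$. Our proof does not cover repeated passes over the same samples. Finally, we do not know a hard loss that can be evaluated in polynomial time.

\appendix

\section{Technical lemmas}\label{ap:tech}

\begin{proof}[The proof of Lemma~\ref{le:trunc}: Truncation under a memory bound]
For $J\subset\Rs$, let $\Pi_J$ keep the monomials that have at least $q$ variables of every link in $J$. By inclusion--exclusion,
\[
\bar\Psi-\Pi\bar\Psi=-\sum_{J\ne\emptyset}(-1)^{|J|}\,\Pi_J\bar\Psi .
\]
Fix $J$, put $u:=|J|$, and condition on the variables of the links outside $J$. Regard a coordinate $\Psi_v(\beta)$ as a function of the variables of the links in $J$ and of all the fresh signs.

For each $t\in J$ and $j\in I$, form a group that consists of $x^t_j$ and $\lfloor M/u\rfloor$ fresh signs of time $j$. We choose the groups to be disjoint. Each has more than $M/u$ elements, and $\Psi_v(\beta)$ is symmetric within each group. For $A\subset J\times I$, the coefficient $\widehat\Psi_v(A)$ is also the coefficient of $\bar\Psi_v$. It is shared by at least $(M/u)^{|A|}$ monomials, obtained by choosing one element from each group indexed by $A$. Different sets $A$ give different monomials.

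Put $\varrho^2:=4u/M\le1$ and $s:=1+\varrho^2$. Every monomial kept by $\Pi_J$ has $|A|\ge qu$. Hence \eqref{eq:bonami} gives
\[
\E|\Pi_J\bar\Psi_v|\le2^{-qu}\Big(\sum_{A\subset J\times I}4^{|A|}\widehat\Psi_v(A)^2\Big)^{1/2}\le2^{-qu}\big(\E|\Psi_v|^s\big)^{1/s}.
\]
By H\"older's inequality and the bounds on $|V|$ and $\Psi$,
\[
\sum_v\big(\E|\Psi_v|^s\big)^{1/s}\le|V|^{1-1/s}\big(2^{M(s-1)}\E\norm{\Psi}_1\big)^{1/s}\le2^{2M\varrho^2}\big(1+\E\norm{\Psi}_1\big).
\]
Here $2M\varrho^2=8u$. Removing the conditioning and summing over $J$ gives the factor $(1+2^{8-q})^{|\Rs|}-1\le|\Rs|\,2^{9-q}$.
\end{proof}

The second lemma describes a single register of the objective in Section~\ref{subsec:land}.

\begin{lemma}\label{le:register}
Fix a level $k$, a codeword $c$, and numbers $A,B\in[0,E_k]$ and $\iota\in[0,1]$. Put
\[
H(u):=\omega(\norm{u})-A\,g_k^0(u)-B\,g_k^c(u)-\gamma_k^c(u)-\iota\ip{\hat c,\pi(u)}.
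\]
If $\norm{\nabla H(u)}\le1$, then either $g_k^c(u)=1$, or $g_k^0(u)=1$ and $\iota<1$.
\end{lemma}

\begin{proof}
We drop the indices $k$ and $c$ from $\ell,E,\alpha,z,\zeta$. We have $\kappa\ge32$, $0\le\chi'\le3/2$ and $0\le\alpha'\le\kappa^2$. For $u\ne0$, the function $H$ depends only on $(\rho,z)$, and
\begin{equation}\label{eq:polar}
\norm{\nabla H}^2=H_\rho^2+\frac{1-z^2}{\rho^2}H_z^2,\qquad -H_z\ge8\alpha\zeta+\iota\varpi .
\end{equation}

\emph{Case 1: $\rho\ge4\ell$.} Here $H_\rho=4$, which is impossible.

\emph{Case 2: $4\le\rho<4\ell$.} Here $\varpi'=0$ and $\alpha\ge\kappa(\min\{\rho,3\ell\}-3/2)\ge\kappa\rho/2$. If $\zeta>0$, then $1-z^2\ge(1-\zeta)/4$. So \eqref{eq:polar} gives $\zeta^2(1-\zeta)\le1/(4\kappa^2)$.

Suppose that $\zeta\le1/2$. Then $\zeta^2\le1/(2\kappa^2)$ and $z\le7/8$, so $g_k^c$ does not contribute to $H_\rho$. Thus $H_\rho\ge4-\alpha'\zeta^2>1$, which is impossible. Hence $\zeta>1/2$, and so $1-\zeta\le\kappa^{-2}$. It follows that $A-E\zeta^2\le2E/\kappa^2=\ell$. If $\rho\le3\ell$, then
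\[
H_\rho\le4+\chi'(\rho/\ell-1)\,\frac{A-E\zeta^2}{\ell}-\kappa\zeta^2\le4+\frac32-\frac\kappa2<-1,
\]
which is again impossible. Therefore $\rho>3\ell$ and $z\ge15/16$, which gives $g_k^c(u)=1$.

\emph{Case 3: $\rho<4$.} Near such a point $g_k^0=1$ and $g_k^c=0$. It remains to exclude $\iota=1$. Suppose that $\iota=1$. If $\rho\le3$, then $\ip{\hat c,\pi(u)}=6\ip{\hat c,u}$ and $\ip{\nabla\gamma_k^c,\hat c}\ge0$. Hence $-\ip{\nabla H,\hat c}\ge6-4>1$. If $3<\rho<4$, then $\varpi/\rho\ge9/2$, and \eqref{eq:polar} gives $|z|\ge0.97$. For $z<0$ we get $H_\rho\ge4$. For $z>0$ we get $\zeta^2\ge1/2$ and $H_\rho\le4-\kappa/2$. Each possibility contradicts $\norm{\nabla H}\le1$.
\end{proof}

\section{The proof of technical results in Section~\ref{sec:lower}}

\subsection{The proof of Lemma~\ref{le:land}: The hidden path}\label{ap:land}
If $z_c>3/4$ and $z_{c'}>3/4$ at the same point, then $\norm{\hat c+\hat c'}>3/2$. This gives $\ip{\hat c,\hat c'}>1/8$, so $c=c'$. Thus at every point and every level, at most one ramp is positive. At most one gate is positive as well, since $g_k^0>0$ requires $\rho<2\ell_k$ and $g_k^c>0$ requires $\rho>2\ell_k$.

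All gates and ramps are nonnegative and have Lipschitz gradients. On their zero sets the gradients vanish, and the Hessians vanish almost everywhere. Consequently,
\begin{equation}\label{eq:overlap}
\parbox{0.86\textwidth}{at each $w$ and for each $k$, at most one address contributes a ramp at position $k$, and at most one address contributes a pointer at position $k$.}
\end{equation}
This applies to values, to gradients and, almost everywhere, to Hessians.

\paragraph{Part (a):}
We use $\norm{\nabla z_c}\le1/\rho$ and $\norm{\nabla^2z_c}\le3/\rho^2$. A gate at level $k$ has values in $[0,1]$, gradient norm at most $14/\ell_k$, and Hessian $O(\ell_k^{-2})$. A ramp at level $k$ vanishes for $\rho\le1$, has gradient and Hessian $O(\kappa^2)$, and satisfies
\begin{equation}\label{eq:depth}
0\le\gamma_k^c\le E_k+3\kappa\ell_k=E_{k+1}-E_k\le\kappa^2\ell_k .
\end{equation}
Since $\sum_{j>k}1/\ell_j\le1/\ell_k$, the product rule shows that $\phi_{a,0}$ has gradient and Hessian $O(\kappa^2)$.

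The map $\pi$ has norm at most $21$, and its first two derivatives have operator norm $O(1)$. The vector $(\vartheta_{a,i}/\sqrt b)_{i\ge1}$ has norm at most one. So $\sum_{i\ge1}\vartheta_{a,i}\phi_{a,i}$ has value, gradient and Hessian $O(1)$.

By \eqref{eq:overlap}, $\Phi_\vartheta$ has gradient and Hessian $O(K^3)$. Finally, $(2+6/\kappa)^K\le2^Ke^{3/16}$, so $|\Phi_\vartheta|\le E_{K+1}+21K=O(K^32^K)$.

\paragraph{Part (b):}
By downward induction on $k$, we find symbols $s_K,\dots,s_1$ such that $g_k^{s_k}(w_k)=1$ and $(s_k,\dots,s_K)$ is the upper part of an address on the path. Suppose that $s_{k+1},\dots,s_K$ have been found. The path addresses with this upper part are $a^t$ for $t_0\le t<t_0+2^k$, for some $t_0$. Put $t_1:=t_0+2^{k-1}$ and $c:=c_{t_1}$. Position $k$ is empty for $t<t_1$ and holds $c$ for $t\ge t_1$.

We view $W-\Phi_\theta$ as a function of $w_k$. A pointer at a position other than $k$ depends on $w_k$ only through a gate. By \eqref{eq:overlap}, all these pointers together contribute at most $21\cdot14K/\ell_1<1/2$ to the norm of the gradient. Every other feature that depends on $w_k$ contains the gates of all levels above $k$, so it vanishes unless $t_0\le t<t_0+2^k$. The surviving terms are the following.
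\begin{itemize}
\item The ramps at positions below $k$ give $A\,g_k^0(w_k)+B\,g_k^c(w_k)$. By \eqref{eq:overlap} and \eqref{eq:depth}, $0\le A,B\le E_k$.
\item The ramp of link $t_1$ gives $\gamma_k^c(w_k)$.
\item The pointer of link $t_1-1$ gives $\iota\ip{\hat c,\pi(w_k)}$. Here $\iota$ is the product of the gates of $a^{t_1-1}$ at the levels below $k$.
\end{itemize}
Hence $\norm{\nabla H(w_k)}\le1$ for the function $H$ of Lemma~\ref{le:register}. We set $s_k:=c$ if $g_k^c(w_k)=1$. Otherwise $g_k^0(w_k)=1$ and $\iota<1$, and we set $s_k:=0$.

The induction ends with a path address $a^t=(s_1,\dots,s_K)$ whose gates all equal one. Suppose that $t<T$, and let $k$ be its lowest empty position. At step $k$ we had $t=t_1-1$, and therefore $\iota=1$. This contradicts $s_k=0$. So $t=T$ and $g_1^{c_T}(w_1)=1$. At most one gate of level one is positive, which gives uniqueness.\qed

\subsection{The proof of Lemma~\ref{le:table}: The choice of code and table}\label{ap:table}
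Draw $N$ numbered codewords and all table entries independently and uniformly. Addresses are indexed by the numbers of their codewords. We show that (a) and (c) hold with probability $1-o(1)$ as $M\to\infty$, and that (b) holds with probability at least $1/2-o(1)$.

\paragraph{Part (a):}
By Hoeffding's inequality, the failure probability is at most $N^2e^{-b/128}=o(1)$.

\paragraph{Part (b):}
There are $e^{O(\lambda^5)}$ pairs of distinct addresses. Each pair satisfies $|\frac1R\sum_r\sg(a,r)\sg(a',r)|\le M^{-2}$ except with probability $2e^{-M/2}$. When all pairs do so, we have
\[
\big|\E[y\,\sg(a,r)\mid i]-\theta_{a,i}\big|\le(T+1)M^{-2}\le1/M\quad\text{for all }\bc,a,i.
\]
It remains to bound the effect of the projection. For fixed codeword numbers and a random table, $y$ is a sum of at most $2\lambda M$ independent uniform signs. Hence $\E|y-\bar y|\le4\lambda Me^{-4\lambda}\le M^{-3}$. By Markov's inequality, with probability at least $1/2$ the average of $\E_{\mathbb P_{\bc}}|y-\bar y|$ over $\bc$ is at most $2M^{-3}$. In that case $\E_{\mathbb P_{\bc}}|y-\bar y|\le M^{-2}$ for all but a $2/M$ fraction of the sequences. For those sequences, the projection changes each coefficient by at most $(b+1)M^{-2}\le1/M$.

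\paragraph{Part (c):}
Put $\epsilon_0:=1/(10M)$. The polynomials of degree at most $D$ form a space of dimension at most $\Gamma$. Its unit sphere in the norm $\E|p|$ has an $\epsilon_0/(4\Gamma)$-net of size at most $(12\Gamma/\epsilon_0)^\Gamma$. By \eqref{eq:sup}, each net element is bounded by $\Gamma$, and each point of the sphere is uniformly within $\epsilon_0/4$ of a net element.

For fixed $a$, the $N$ points $(c,\sg(a[c],\cdot))$ are independent and uniform on the cube. So the empirical mean of $|p|$ for a net element deviates from one by more than $\epsilon_0/2$ with probability at most $2\exp(-N\epsilon_0^2/(2\Gamma^2))\le2e^{-\Gamma^2/2}$. A union bound over the net and over the at most $(N+1)^K$ addresses proves the claim.\qed

\subsection{The proof of Lemma~\ref{le:hide}: The left half hides the right half}\label{ap:hide}
Let $t_1$ be the first link of $\Rs$. Then $c_{t_1}$ is the last secret of $\Ls$. We compare the true expectation $\E$ with an ideal expectation $\Et$. Under $\Et$, the secrets $c_\Ls$ are uniform, and all variables $x^t_j$ with $t\in\Rs$ are fresh signs.

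\paragraph{Step 1: Comparing $\E$ and $\Et$.}
Let $X$ be a real polynomial in the variables of the links in $\Rs$, of degree at most $Kq$ in each link. Suppose that its coefficients are functions of $c_\Ls$ that have degree at most $Kq+1$ in $c_{t_1}$. We claim that
\begin{equation}\label{eq:transfer}
2^{-1/2}\,\Et|X|\le\E|X|\le2^{1/2}\,\Et|X| .
\end{equation}
We replace the links of $\Rs$ by fresh signs one at a time, starting from the last. When we reach link $t$, we fix the signs introduced so far and all secrets other than $c_t$. The later links have already been replaced. So $X$ depends on $c_t$ only through the row $\sg(a^t,\cdot)$ and through the content of link $t-1$, or through the coefficients if $t=t_1$. Thus $X=p(c_t,\sg(a^t,\cdot))$ for a polynomial $p$ of degree at most $2Kq+1\le D$.

By Lemma~\ref{le:table}(c), the average of $|X|$ over $c_t$ lies within a factor $1\pm1/(10M)$ of $\E|p|$. Now apply the same lemma to $p(\cdot,s)$ for each fixed $s\in\{\pm1\}^R$. It shows that the same bound holds when the row $\sg(a^t,\cdot)$ is replaced by an independent uniform row. Since the $r_j$ are distinct, this replacement turns the variables of link $t$ into fresh signs. There are at most $M$ replacements, and $\big(\frac{10M+1}{10M-1}\big)^M<2^{1/2}$. This proves \eqref{eq:transfer}.

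\paragraph{Step 2: The approximation.}
Let $I=(\tau_0,\tau_1]$ and $\tau_0\le\tau\le\tau_1$. For an integer sequence $\beta$, the matrices $A_j(\cdot+\beta_j)$ form a program on $(\tau_0,\tau]$. Let $P_\tau^\beta(c_\Ls)$ be its law for the segment $\Ls$, and let $Q_\tau^\beta(c_\Ls)$ be given by $\mathsf A_{h-1}$. For $\tau=\tau_0$ we take $Q^\beta_\tau=P^\beta_\tau$.

Treat the variables $x$ of the links in $\Rs$ as free signs, and let $\beta_j$ be $\sum_{t\in\Rs}x^t_j$ plus $M$ fresh signs. With $\Pi$ as in Lemma~\ref{le:trunc}, define
\[
P_\tau:=\E[P^\beta_\tau\mid x],\qquad\bar Q_\tau:=\E[Q^\beta_\tau\mid x],\qquad\nu_\tau:=\Pi\bar Q_\tau,\qquad\nu:=\nu_{\tau_1},
\]
where the averages are over the fresh signs in $\beta$ only. At the true values of $x$ we have $P_{\tau_1}=P$. Each coefficient of $\bar Q_\tau$ has $\ell_1$ norm at most $B_{h-1}$, and $\Pi$ keeps at most $(m+1)^{q2^{h-1}}\le2^{2^hq\lambda}$ monomials. This gives the stated bound on $\norm{\nu}_1$.

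Let $\bar A_\tau$ be the transition matrix at time $\tau$, averaged over all fresh signs, so that $P_\tau=P_{\tau-1}\bar A_\tau$. It has degree at most one in each link of $\Rs$ and degree at most one in $c_{t_1}$. Put $\Ec_\tau:=\nu_{\tau-1}\bar A_\tau-\nu_\tau$. Then
\begin{equation}\label{eq:step}
P_\tau-\nu_\tau=(P_{\tau-1}-\nu_{\tau-1})\bar A_\tau+\Ec_\tau .
\end{equation}
Stochastic matrices do not increase the $\ell_1$ norm, and $\nu_{\tau_0}=P_{\tau_0}$. Therefore, pointwise,
\begin{equation}\label{eq:tele}
\norm{P-\nu}_1\le\sum_{\tau\in I}\norm{\Ec_\tau}_1 .
\end{equation}
The purpose of \eqref{eq:tele} is that each $\Ec_\tau$ has low degree, although $P-\nu$ does not.

\paragraph{Step 3: The ideal error.}
Let $Z$ be a weight of order $(K-h)q$. Under $\Et$, the variables of $\Rs$ that occur in $Z$ are independent of $c_\Ls$ and of those with times in $I$. When they are fixed, $Z$ is a weight of the same order for $\Ls$. Thus $\mathsf A_{h-1}$ gives
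\[
\Et\big[Z\norm{P_\tau-\bar Q_\tau}_1\big]\le\delta_{h-1}\Et Z,\qquad\Et\big[Z\norm{Q_\tau^\beta}_1\big]\le2\,\Et Z .
\]
Apply Lemma~\ref{le:trunc} for each fixed $c_\Ls$, with $\Psi(\beta):=Q_\tau^\beta(c_\Ls)$. Since $|\Rs|2^{9-q}\le\delta_0$, it gives $\Et[Z\norm{\bar Q_\tau-\nu_\tau}_1]\le3\delta_0\Et Z$. Hence $\Et[Z\norm{P_\tau-\nu_\tau}_1]\le4\delta_{h-1}\Et Z$ for every $\tau$. By \eqref{eq:step},
\begin{equation}\label{eq:ideal}
\Et\big[Z\norm{\Ec_\tau}_1\big]\le8\delta_{h-1}\,\Et Z .
\end{equation}

\paragraph{Step 4: The true error.}
Write $Z=|X_0|$, where $X_0$ is the polynomial that defines the weight. Each coordinate of $\Ec_\tau$ has degree at most $q$ in each link of $\Rs$, and degree at most $hq+1$ in $c_{t_1}$. The polynomial $X_0$ has degree at most $(K-h)q$ in each link of $\Rs$ and in $c_{t_1}$. So \eqref{eq:transfer} applies to $X_0$ and to each coordinate of $X_0\Ec_\tau$. Together with \eqref{eq:ideal}, it gives $\E[Z\norm{\Ec_\tau}_1]\le16\delta_{h-1}\E Z$. Finally, \eqref{eq:tele} and $32m\le M^3$ yield $\E[Z\norm{P-\nu}_1]\le\frac12\delta_h\E Z$.\qed

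\subsection{The proof of Lemma~\ref{le:rec}: The recursion}\label{ap:rec}

\paragraph{The case $h=0$:}
There is one link, with variables $x_j$, and $|I|\le M$. Let $\mu$ be the law of a sum of $M+1$ fresh signs. By symmetry, the sum of $x_j$ and $M$ fresh signs has density $1+x_jy/(M+1)$ with respect to $\mu$. Let $P^y$ be the law of the final state for a fixed label sequence $y$. Then
\[
P=\E_{y\sim\mu^I}\Big[P^y\sum_{A\subset I}\prod_{j\in A}\frac{x_jy_j}{M+1}\Big].
\]
Let $Q$ keep the terms with $|A|<q$. The products are orthogonal under $\mu^I$ and have squared norm $(M+1)^{-|A|}$. By the Cauchy--Schwarz inequality, for all values of the secret,
\[
\norm{P-Q}_1\le\Big(\sum_{s\ge q}\binom Ms(M+1)^{-s}\Big)^{1/2}\le\Big(\frac2{q!}\Big)^{1/2}\le2^{-q}\le\delta_0 .
\]
The address of the link is fixed, so $Q$ has degree less than $q$ in its content. Also $\norm{Q}_1\le2=B_0$. This proves $\mathsf A_0$.

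\paragraph{The inductive step:}
Let $1\le h\le K-1$ and assume $\mathsf A_{h-1}$. Split $I$ into consecutive intervals $I_1$ and $I_2$ of length at most $2^{h-1}M$. Let $P_1$ be the law of the state after $I_1$, and let $\nu$ be its approximation from Lemma~\ref{le:hide}.

Fix $c_\Ls$ and a state $v$. On $I_2$, the links of $\Ls$ add known shifts to the labels. We absorb these shifts, and $M$ of the fresh signs of each label, into the transition matrices. Started at $v$, this gives a program for the segment $\Rs$. Let $P^v$ be its law and let $Q^v$ be given by $\mathsf A_{h-1}$. Then $P=\sum_vP_1(v)P^v$, and we define
\[
Q:=\sum_v\nu(v)\,Q^v .
\]
The last secret enters $\nu$ only as the content of the last link, with degree less than $q$. It enters $Q^v$ with degree at most $hq$. This proves (i). We also have $\norm{Q}_1\le2^{2^hq\lambda}B_{h-1}^2=B_h$, which is (ii).

For (iii), let $Z$ be a weight of order $(K-1-h)q$. For fixed $c_\Ls$, the product $Z|\nu(v)|$ is a weight of order $(K-h)q$ for the segment $\Rs$ and the interval $I_2$. Hence Lemma~\ref{le:hide} and $\mathsf A_{h-1}$ give
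\begin{align*}
\E\big[Z\norm{P-Q}_1\big]&\le\E\big[Z\norm{P_1-\nu}_1\big]+\sum_v\E\big[Z|\nu(v)|\,\norm{P^v-Q^v}_1\big]\\
&\le\tfrac12\delta_h\E Z+\delta_{h-1}\E\big[Z\norm{\nu}_1\big]\le\big(\tfrac12\delta_h+2\delta_{h-1}\big)\E Z\le\delta_h\E Z .
\end{align*}
This proves $\mathsf A_h$.\qed

\subsection{The proof of Lemma~\ref{le:guess}: The last address cannot be guessed}\label{ap:guess}
The pairs $(i_j,r_j)$ are independent of $\bc$, and the $r_j$ are distinct except with probability $m^2/R\le1/M$. Fix such pairs and the seed. The algorithm is now a program on $(0,m]$, in which the projection of the label is part of the matrices $A_j$. Its guess is a function $\check c(v)$ of the final state.

By \eqref{eq:label}, the law of that state is $P$ for the segment of height $K$ that contains all links. Lemmas~\ref{le:hide} and~\ref{le:rec}, with $Z=1$, give a polynomial $\nu$ with $\E\norm{P-\nu}_1\le1/M$. In particular, $\E\norm{\nu}_1\le2$.

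Fix all secrets other than $c_T$. Since $K\ge2$, the links $T-1$ and $T$ both lie in the right half. So $\nu(v)=p_v(c_T,\sg(a^T,\cdot))$ for a polynomial $p_v$ of degree at most $2q\le D$. By \eqref{eq:sup} and Lemma~\ref{le:table}(c),
\[
\E_{c_T}\big[\mathbf 1\{c_T=\check c(v)\}\,|\nu(v)|\big]\le\frac{\max|p_v|}{N}\le\frac{2\Gamma}{N}\,\E_{c_T}|\nu(v)| .
\]
Sum over $v$ and average over the other secrets. The guess is correct with probability at most $1/M+4\Gamma/N\le2/M$. Adding the probability of a repeated $r_j$ completes the proof.\qed

\subsection{The proof of Theorem~\ref{th:lower}: The choice of parameters}\label{ap:lower}
Throughout, $\sigma/\eps$ is large enough for powers of $\Theta$ to absorb absolute constants. Put
\[
M:=\big\lfloor\sigma^2\eps^{-2}\Theta^{-17}\big\rfloor,
\]
so that $\lambda\le2\Theta$. Let $K$ be the largest integer with $2^K\le\min\{T_\star\Theta^{-7},M\lambda^{-5}\}$. Then \eqref{eq:K} holds. We have $Kb=O(\lambda^5)\le d$, and the loss ignores any additional coordinates. Moreover, $|\Xi|\le M^6\le(\sigma/\eps)^{12}$.

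Our family consists of the distributions $\mathbb P_{\bc}$ with $\bc$ good. For these, $\norm{\widehat\theta}_\infty\le2$. By Lemma~\ref{le:land}(a), the expected loss $\bar f=W-\Phi_{\widehat\theta}$ has a $3\Lambda$-Lipschitz gradient and satisfies $\bar f(0)-\inf\bar f\le4\Lambda2^K$. The coefficient array of a single loss \eqref{eq:loss} is bounded by $(b+1)Y$. So the smoothness constant of $\bar f(\cdot\,;\xi)$ and the norm $\norm{\nabla\bar f(w;\xi)-\nabla\bar f(w)}$ are both at most
\[
4+\Lambda\big((b+1)Y+2\big)=O(\lambda^8\sqrt M)\le\frac{\sigma}{4\eps}.
\]
Define
\[
f(w;\xi):=\frac{16\eps^2}{\mu}\,\bar f\Big(\frac{\mu w}{4\eps};\xi\Big),\qquad
\mu:=\begin{cases}4L\eps/\sigma&\text{in the smooth-sample setting,}\\ L/(3\Lambda)&\text{in the bounded-variance setting.}\end{cases}
\]
This multiplies gradients by $4\eps$ and smoothness constants by $\mu$. Hence the noise and smoothness claims of the theorem hold. The initial gap is at most $16\Lambda2^K\Delta/T_\star$ in the first setting and $192\Lambda^22^K\Delta/T_\star$ in the second. Both are at most $\Delta$, because $\Lambda=O(\Theta^3)$ and $2^K\le T_\star\Theta^{-7}$.

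Suppose that $\norm{\nabla f(w)}\le\eps$, and put $w':=\mu w/(4\eps)$. Then
\[
\norm{\nabla(W-\Phi_\theta)(w')}\le\frac14+\frac{2\Lambda}{M}\le\frac12 .
\]
By Lemma~\ref{le:land}(b), a fixed function of $w$ equals $c_T$.

The algorithm in the theorem has at most $M$ bits. It also has at most $m$ samples, since
\[
m=2^{K-1}M\ge\frac M4\min\{T_\star\Theta^{-7},M\lambda^{-5}\}\ge\frac{\sigma^2}{\eps^2\Theta^{40}}\min\Big\{T_\star,\frac{\sigma^2}{\eps^2}\Big\}.
\]
By Lemma~\ref{le:guess} and Lemma~\ref{le:table}(b), its success probability, averaged over the good sequences, is at most $(3/M)/(1-2/M)\le1/10$. So the same bound holds for at least one good sequence.\qed

\section{The proof of Theorem~\ref{th:upper} and Corollary~\ref{co:threshold}: The upper bounds}\label{ap:upper}

\paragraph{Part (a):}
Let $C$ be a large constant and put $n_0:=\lceil CL\Delta/\eps^2\rceil$. Let $p:=\lceil\sigma/\eps\rceil$ in the smooth-sample setting and $p:=1$ otherwise. Start at $w^0:=0$.

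When $p$ divides $t$, let $v^t$ be the average of $\lceil C\sigma^2/\eps^2\rceil$ new stochastic gradients at $w^t$. Otherwise, let $v^t$ be $v^{t-1}$ plus the average of $\nabla f(w^t;\xi)-\nabla f(w^{t-1};\xi)$ over $p$ new samples. We store the running sums and the argument of the proximal operator on finite grids. The step actually taken is therefore
\[
w^{t+1}=\prox_{\eta\psi}(w^t-\eta\widetilde v^{\,t}),
\]
where $\widetilde v^{\,t}$ includes all rounding errors. Grid spacings $\eps\Upsilon^{-O(1)}$ for the sums and $\eta\eps\Upsilon^{-O(1)}$ for the arguments ensure $\norm{\widetilde v^{\,t}-v^t}^2\le\eps^2/C$. The output is $w^t$ for an index $t<n_0$ chosen uniformly by the seed. The number of samples is $O(T_\star\sigma^2\eps^{-2})$.

Put $e^t:=\widetilde v^{\,t}-\nabla f(w^t)$ and $s^t:=w^{t+1}-w^t$. Between two restarts, $v^t-\nabla f(w^t)$ is a martingale. Its initial variance is at most $\eps^2/C$, and its increment at step $t$ has variance at most $L^2\E\norm{s^{t-1}}^2/p$. Summing over $t<n_0$ gives
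\[
\sum_t\E\norm{e^t}^2\le\frac{4n_0\eps^2}{C}+2L^2\sum_t\E\norm{s^t}^2 .
\]
Smoothness of $f$ and the optimality condition of the proximal step give
\begin{equation}\label{eq:descent}
F(w^{t+1})\le F(w^t)-\ip{e^t,s^t}-\tfrac32L\norm{s^t}^2\le F(w^t)+\tfrac1{3L}\norm{e^t}^2-\tfrac34L\norm{s^t}^2 .
\end{equation}
These two estimates imply $\frac L{12}\sum_t\E\norm{s^t}^2\le\Delta+4n_0\eps^2/(3CL)$. The proximal operator is nonexpansive, so $\norm{G_\eta(w^t)}\le2L\norm{s^t}+\norm{e^t}$. Hence the output satisfies $\E\norm{G_\eta(w^t)}^2=O(\eps^2/C)$. For large $C$, it is $\eps$-stationary with probability at least $0.9$.

The algorithm keeps $O(1)$ vectors, since $w^t$ and $w^{t-1}$ can be recomputed from their proximal arguments. By the bound on $\sum_t\E\norm{s^t}^2$, Assumption~\ref{as:var} and $\norm{\nabla f(w)}\le G_0+L\norm{w}$, every stored vector has second moment $\Upsilon^{O(1)}$ in units of its grid spacing. By Markov's inequality and a union bound, $O(\log\Upsilon)$ bits per coordinate suffice for the whole run with probability at least $0.9$. We abort on overflow.

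\paragraph{Part (b):}
By \eqref{eq:descent} with $e^t=0$, an exact proximal gradient step decreases $F$ by at least $\frac34\norm{G_\eta(w^t)}\norm{s^t}$. So the ball of radius $6\Delta/\eps$ around the origin contains a point with $\norm{G_\eta}\le\eps/4$. The map $G_\eta$ is $5L$-Lipschitz. Hence a fixed $\eps/(20L)$-net $\mathcal N$ of this ball, with $|\mathcal N|\le(1+240L\Delta/\eps^2)^d$, contains a point with $\norm{G_\eta}\le\eps/2$.

Store $O(\log(2|\mathcal N|))$ groups of $O(\sigma^2/\eps^2)$ samples each. For each $w\in\mathcal N$, estimate $\norm{G_\eta(w)}$ from the average gradient of each group, and take the median of these estimates. By nonexpansiveness and the inequalities of Chebyshev and Hoeffding, all medians are within $\eps/4$ of their true values with probability at least $2/3$. The net point with the smallest median is then $\eps$-stationary.\qed

\paragraph{Corollary~\ref{co:threshold}:}
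The first row follows from Theorems~\ref{th:lower} and~\ref{th:upper}(a). The upper bound in the second row is Theorem~\ref{th:upper}(b). For the lower bound in that row, take $f(w;\xi)=\frac L2\norm{w}^2+\sigma\xi\ip{e,w}$ for a unit vector $e$, with $\xi\in\{\pm1\}$ and $\E\xi=\pm2\eps/\sigma$. An $\eps$-stationary point reveals the sign of $\E\xi$. The two distributions have Kullback--Leibler divergence $O(\eps^2/\sigma^2)$, so $\Omega(\sigma^2/\eps^2)$ samples are necessary.\qed

\end{document}
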